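\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defe}{Definition}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Lloc}{L^1_{\mathrm{loc}}}

\begin{document}
\title{F. Nevanlinna's conjecture in several complex variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32H30, 32A22, 30D35, 32U05}
\keywords{Defect relation, meromorphic map, Wronskian, Bethe algebra, P\'olya peaks}

\begin{abstract}
F. Nevanlinna conjectured, and Drasin proved, that if a meromorphic function on $\bC$ of finite order $\rho$ has deficiency sum two, then $2\rho$ is an integer and all deficiencies are multiples of $1/\rho$. We prove the same statement for functions on $\bC^m$. More generally, we treat meromorphic maps from $\bC^m$ to $\bP^n$ of finite lower order for which the defect relation for hyperplanes is an equality. We determine the possible orders $\rho$, show that the characteristic varies regularly, and bound the number of hyperplanes involved by $2n\rho$. The bound is sharp and independent of $m$. The main step is to show that every scaling limit of such a map is governed by a homogeneous algebraic function. Examples are given in the appendix.
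\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a non-constant meromorphic function on $\bC$. The deficiencies of $f$ add up to at most two. In 1929, F. Nevanlinna \cite{Ne} conjectured that functions of finite order $\rho$ attain this bound only under strong restrictions. In particular, $2\rho$ should be an integer and each deficiency should be a multiple of $1/\rho$. Pfluger \cite{Pf} treated entire functions, Weitsman \cite{We} bounded the number of deficient values by $2\rho$, and Drasin \cite{Dr} proved the conjecture. Eremenko \cite{E1} then showed that it is enough to assume that $f$ has finite lower order and few critical points.

The defect relation has long been available for maps from $\bC^m$ to $\bP^n$. In this article we study the maps for which it is an equality. We begin by recalling the basic notions.

\subsection{Value distribution in several variables}
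Let $f:\bC^m\dashrightarrow\bP^n$ be a meromorphic map and let $F=(F_0,\dots,F_n)$ be a reduced representation of $f$ by entire functions. Throughout, $f$ is \emph{linearly non-degenerate}; that is, the $F_i$ are linearly independent. Write $\M_r v$ for the mean of a function $v$ over the sphere $|z|=r$. If $H$ is the hyperplane defined by a linear form $a$, one sets
\[
T(r)=\M_r\log\|F\|-\M_1\log\|F\|,\qquad
m_f(r,H)=\M_r\log\frac{\|a\|\,\|F\|}{|a(F)|},\qquad
\delta(H)=\liminf_{r\to\infty}\frac{m_f(r,H)}{T(r)}.
\]
The number $\delta(H)\in[0,1]$ is the \emph{deficiency} of $H$. The \emph{order} and \emph{lower order} of $f$ are the upper and lower limits of $\log T(r)/\log r$. Either $f$ is rational, or $T(r)/\log r\to\infty$ and $f$ is called \emph{transcendental}.

Hyperplanes $H_j$ are in \emph{general position} if any $n+1$ or fewer of their defining forms are linearly independent. In this case,
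\begin{equation}\label{eq:defect}
\sum_j\delta(H_j)\le n+1 .
\end{equation}
This is due to Cartan \cite{Ca} for $m=1$; for general $m$, see Stoll \cite{St} and Vitter \cite{Vi}.

\subsection{The problem}
What does equality in \eqref{eq:defect} imply for a map of finite lower order? If the order is finite and $n+1$ of the hyperplanes have deficiency one, then the order is an integer, by work of Noguchi \cite{No}. This covers maps which behave like exponentials of polynomials. It does not cover, for instance, a quotient of Airy functions of a polynomial. To our knowledge, Drasin's theorem has not been extended to $m\ge2$, even for $n=1$.

For $m=1$ and $n\geq 2$, Eremenko conjectured that few inflection points force rational order and regular growth \cite{E3}. He also described the extremal curves for a different defect relation, with bound $2n$ \cite{E2}. Our arguments include the case $m=1$, but we claim no priority for it. The contribution of this paper is the case $m\ge2$.

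\subsection{Main results}
Put
\[
\cO_n=\{\,1+k/q \mid k,q\in\bZ,\ k\ge0,\ 2\le q\le n+1\,\}.
\]

\begin{thm}\label{t:main}
Suppose $f$ has finite lower order $\rho$. Let $(H_j)_{j\in J}$ be hyperplanes in general position with $\delta(H_j)>0$ and $\sum_j\delta(H_j)=n+1$. Then:
\begin{enumerate}
\item[(i)] $\rho\in\cO_n$;
\item[(ii)] $T(tr)/T(r)\to t^\rho$ as $r\to\infty$, for every $t>0$; in particular, $f$ has order $\rho$;
\item[(iii)] $|J|\le 2n\rho$, and $|J|\le(n+1)\rho$ if $2\rho\notin\bZ$;
\item[(iv)] if $n=1$, then every $\delta(H_j)$ is an integer multiple of $1/\rho$.
\end{enumerate}
\end{thm}

For all $m$ and $n$, every element of $\cO_n$ occurs, and the bound $2n\rho$ is attained whenever $2\rho$ is an integer; see Appendix \ref{s:examples}.

Eremenko's theorem on functions with few critical points does not extend literally. Indeed, $z_2+g(z_1)$ has no critical points, and its order can be anything. The remedy is to measure ramification along all curves at once. Let $\cC$ be the vector space of polynomial curves
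\begin{equation}\label{eq:curve}
\gamma(t)=z+b_1t+\dots+b_nt^n,\qquad z,b_1,\dots,b_n\in\bC^m .
\end{equation}
The Wronskian $\Wr(F_0\circ\gamma,\dots,F_n\circ\gamma)(0)$ is a polynomial in $b=(b_1,\dots,b_n)$ whose coefficients are entire functions of $z$. (It is the Wronskian jet differential; cf. \cite{Br}.) Let $|W|(z)$ be the Euclidean norm of its vector of coefficients.

\begin{defe}
The ramification function of $f$ is $N_W(r)=\M_r\log|W|-\M_1\log|W|$.
\end{defe}

For $m=1$, this is the usual counting function of the zeros of the Wronskian. For $n=1$, it is the counting function of the ramification divisor plus the characteristic of the Gauss map $z\mapsto[df(z)]$.

\begin{thm}\label{t:ram}
Suppose $f$ is transcendental of finite lower order $\rho$, and $N_W(r)=o(T(r))$. Then conclusions (i) and (ii) of Theorem \ref{t:main} hold.
\end{thm}

\subsection{Idea of the proof}
As in the potential-theoretic method of Eremenko and Sodin \cite{ES}, we replace $\log\|F\|$ by its scaling limits. Both theorems rest on the following description of these limits.

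\begin{thm}\label{t:structure}
Assume the hypotheses of Theorem \ref{t:main} or of Theorem \ref{t:ram}. Then $\rho\in\cO_n$. Moreover, every sequence $r_k\to\infty$ has a subsequence along which, for suitable entire functions $h_k$,
\[
\frac{\log\|F(r_kz)\|-\re h_k(z)}{T(r_k)}\ \longrightarrow\ u(z)=\max\{\re X\mid Q(z,X)=0\}\qquad\text{in }\Lloc(\bC^m).
\]
Here $Q=X^{n+1}+Q_2(z)X^{n-1}+\dots+Q_{n+1}(z)$, each $Q_d$ is zero or a homogeneous polynomial of degree $d\rho$, and not all $Q_d$ are zero.
\end{thm}

To prove this, we use the Wronskians of all sizes to attach to a scaling limit $n+1$ exponents $s_1\ge\dots\ge s_{n+1}$, with $s_1=u$. We show that the elementary symmetric functions of the one-forms $\partial s_j$ are holomorphic. Along a curve, they are limits of the coefficients of a linear differential equation, and these are controlled by a theorem of Mukhin, Tarasov and Varchenko. Varying the curve gives holomorphy in all variables. The $d$th symmetric function grows like $|z|^{d(\rho-1)}$, which forces $\rho\in\cO_n$. An energy comparison, modelled on the frequency argument for harmonic maps \cite{GS}, then shows that the $s_j$ are homogeneous.

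Finally, we attach to each $H_j$ some components of an open subset of the hypersurface $Q=0$. A monodromy argument reduces the count of these components to a count over a single line in $\bC^m$. It also gives the following rigidity statement, which is specific to several variables.

\begin{cor}\label{c:line}
In Theorem \ref{t:main}, suppose $n=1$ and $|J|>\rho$. Then every limit $u$ in Theorem \ref{t:structure} has the form $|\re\ell^{\rho}|$, where $\ell$ is a linear form on $\bC^m$.
\end{cor}

\section{Differential equations with few apparent singularities}\label{s:ode}

\subsection{Overview}
Linearly independent holomorphic functions on a disc satisfy a monic linear differential equation, whose singularities are the zeros of their Wronskian. We show here that if these zeros are few, then the rescaled coefficients have holomorphic limits. We write $\Delta_R$ for the disc $|t|<R$, and $e_d$ for the $d$th elementary symmetric function.

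\subsection{Recollections on subharmonic functions}
The following facts can be found in \cite[Chapters III, IV]{Ho}.
\begin{enumerate}
\item[(S1)] A sequence of (pluri)subharmonic functions on a domain which is locally bounded above either tends to $-\infty$ locally uniformly, or has a subsequence converging in $\Lloc$ to a (pluri)subharmonic function.
\item[(S2)] Subharmonic functions $\not\equiv-\infty$ lie in $W^{1,1}_{\mathrm{loc}}$. If they converge in $\Lloc$, say $v_k\to v$, then the gradients converge in $\Lloc$, the Riesz measures converge weakly, and the spherical means converge. Also $\limsup_k\sup_Kv_k\le\sup_Kv$ for compact $K$.
\item[(S3)] An inequality between two subharmonic functions which holds almost everywhere holds everywhere.
\end{enumerate}
Let $T_k\to\infty$. By (S2) and Cauchy's estimates, for holomorphic functions $g_k$ of one variable,
\begin{equation}\label{eq:derivative}
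T_k^{-1}\log|g_k|\to v\ \text{ in }\Lloc\quad\Longrightarrow\quad\limsup_k T_k^{-1}\log|g_k'|\le v .
\end{equation}

\subsection{Recollections on the Bethe algebra}
For $I\subset\{1,\dots,\nu\}$, let $\alpha_I=\sum_{\pi\in S_I}\operatorname{sgn}(\pi)\pi$, an element of the group algebra of the symmetric group $S_\nu$. The next result is due to Mukhin, Tarasov and Varchenko \cite{MTV1,MTV2}; for this formulation, see also \cite{Pu,KP}.

\begin{thm}\label{t:MTV}
Let $V\subset\bC[t]$ be a subspace of dimension $q$, and let $t_1,\dots,t_\nu$ be the zeros of its Wronskian, listed with multiplicity. Let $\partial^q+a_1\partial^{q-1}+\dots+a_q$ be the monic differential operator with kernel $V$. Then there is a non-zero vector $v$ in a finite-dimensional representation of $S_\nu$ such that, identically in $t$,
\[
\sum_{|I|=d}\ \prod_{i\in I}(t-t_i)^{-1}\,\alpha_Iv=(-1)^da_d(t)\,v,\qquad 1\le d\le q .
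\]
\end{thm}

With respect to an invariant Hermitian form, $\alpha_I/|I|!$ is an orthogonal projection. Pairing with $v$, we obtain constants $c_I$ such that
\begin{equation}\label{eq:MTV}
a_d(t)=(-1)^d\sum_{|I|=d}c_I\prod_{i\in I}(t-t_i)^{-1},\qquad 0\le c_I\le d!\,.
\end{equation}

\subsection{Limits of Wronskians}
Let $g_1,\dots,g_q$ be holomorphic functions on $\Delta_R$, depending on $k$. Put $\omega_0=1$ and $\omega_j=\Wr(g_1,\dots,g_j)$. Let $K(x,t)$ be the determinant obtained from $\omega_q(x)$ by replacing the row of highest derivatives with $(g_1(t),\dots,g_q(t))$.

\begin{prop}\label{p:ode}
Let $T_k\to\infty$ and $B>0$. Suppose that $\limsup_k T_k^{-1}\log\sup_Y|g_i|\le B$ for all $i$ and all compact $Y\subset\Delta_R$. Suppose also that $T_k^{-1}\log|\omega_j|\to\sigma_j$ in $\Lloc$, where $\sigma_j\ge0$ and $\sigma_q=0$. Put $s_j=\sigma_j-\sigma_{j-1}$. Then, with $C$ depending only on $q$:
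\begin{enumerate}
\item[(a)] each $e_d(2\partial s_1,\dots,2\partial s_q)$ agrees almost everywhere on $\Delta_{R/8}$ with a holomorphic function;
\item[(b)] $|\partial s_j|\le CB/R$ almost everywhere on $\Delta_{R/8}$;
\item[(c)] the positive part of $T_k^{-1}\log|K(x,t)|-CB|x-t|/R$ tends to zero in measure on $\Delta_{R/8}^2$.
\end{enumerate}
\end{prop}

\begin{proof}
We first reduce to polynomials. For large $k$, we have $|g_i|\le e^{2BT_k}$ on $\Delta_{3R/4}$. Replace $g_i$ by its Taylor polynomial of degree $\lceil(2q+2)BT_k/\log(3/2)\rceil$. The error on $\Delta_{R/2}$ is $O(e^{-2qBT_k})$, so $\omega_j$ and $K$ change by $O(e^{-2BT_k})$, locally uniformly there. Since $\sigma_j\ge0$, the functions $T_k^{-1}\log|\omega_j|$ still converge to $\sigma_j$ locally in measure. By (S1), they converge in $\Lloc(\Delta_{R/2})$. Thus we may assume that the $g_i$ are polynomials and that each $\omega_j$ has at most $CBT_k$ zeros in $\bC$.

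The monic operator annihilating the $g_i$ has the Frobenius factorisation
\[
\partial^q+a_1\partial^{q-1}+\dots+a_q=(\partial-y_q)\cdots(\partial-y_1),\qquad y_j=\frac{\omega_j'}{\omega_j}-\frac{\omega_{j-1}'}{\omega_{j-1}} .
\]
Give $y_j^{(l)}$ weight $l+1$. Then $a_d-(-1)^de_d(y_1,\dots,y_q)$ is a universal linear combination of monomials of weight $d$, each containing a derivative. By (S2), $y_j/T_k\to2\partial s_j$ in $\Lloc$. Now remove discs of radius $T_k^{-2/3}$ around the zeros $\tau$ of all the $\omega_j$. Their total area tends to zero. Outside them, for $l\ge1$,
\[
T_k^{-l-1}|y_j^{(l)}(t)|\le l!\,T_k^{-l/3}\cdot T_k^{-1}\sum_\tau|t-\tau|^{-1},
\]
and the right side tends to zero in $\Lloc$. Therefore
\begin{equation}\label{eq:symbol}
(-1)^dT_k^{-d}a_d\to e_d(2\partial s_1,\dots,2\partial s_q)\quad\text{in measure on }\Delta_{R/8}.
\end{equation}

Call a zero $t_i$ of $\omega_q$ \emph{inner} if $|t_i|<R/4$, and \emph{outer} otherwise. Let $S'$ and $S''$ be the sums of $|t-t_i|^{-1}$ over the inner and outer zeros. Since $\sigma_q=0$, there are $o(T_k)$ inner zeros. Hence $S'/T_k\to0$ in $L^1(\Delta_{R/8})$, while $S''\le CBT_k/R$ on $\Delta_{R/8}$. In \eqref{eq:MTV}, the terms which involve only outer zeros add up to a holomorphic function of modulus at most $(S'')^d$. The other terms contribute at most $dS'(S'+S'')^{d-1}$, which is $o(T_k^d)$ in measure. By Montel's theorem, the limit in \eqref{eq:symbol} is holomorphic and bounded by $(CB/R)^d$. This proves (a). The usual bound for the roots of a monic polynomial gives (b).

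For (c), put $S=1+S'+S''$. Then $|a_d|\le S^d$ by \eqref{eq:MTV}, and $|\nabla S|\le S^2$. So, for any solution $y$, the vector $\mathbf y=(y^{(j)}/S^j)_{0\le j<q}$ satisfies $|d\mathbf y|\le CS|\mathbf y|\,|dt|$ along segments avoiding the $t_i$. The function $K(x,\cdot)$ is the solution with initial data $(0,\dots,0,\omega_q(x))$ at $x$. Gronwall's inequality yields
\[
\log|K(x,t)|\le\log|\omega_q(x)|+C\int_{[x,t]}S(\tau)\,|d\tau| .
\]
The first term is $o(T_k)$ in measure. The integral of $\int_{[x,t]}|\tau-t_i|^{-1}|d\tau|$ over $(x,t)\in\Delta_{R/8}^2$ is bounded independently of $t_i$, so $S'$ also contributes $o(T_k)$ in measure. The bound on $S''$ now gives (c).
\end{proof}

\section{Scaling limits}\label{s:limits}

In this section, $f$ is transcendental. We construct its scaling limits in \S\ref{ss:construction} and restrict them to curves in \S\ref{ss:curves}. The hypotheses of our theorems enter in \S\ref{ss:unramified}. In \S\ref{ss:differentials}, we produce holomorphic symmetric differentials.

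\subsection{Construction}\label{ss:construction}
For a tuple $A=(a_1,\dots,a_p)$ of linearly independent linear forms and $\gamma$ as in \eqref{eq:curve}, put
\[
W_A(F;\gamma)=\Wr\big(a_1(F\circ\gamma),\dots,a_p(F\circ\gamma)\big)(0).
\]
The same Wronskian evaluated at $t$ is $W_A(F;\gamma_t)$, where $\gamma_t=\gamma(t+\cdot)$. The flow $\gamma\mapsto\gamma_t$ on $\cC$ is linear and preserves Lebesgue measure.

The function $W_A(F;\cdot)$ is not identically zero, because some $\gamma\in\cC$ passes through $n+1$ points at which the values of $F$ are linearly independent. It is a polynomial in $b$ of degree at most $p(p-1)/2$. Let $|W_A(F)|(z)$ be the norm of its vector of coefficients. Replacing $F$ by $e^hF$ multiplies $W_A$ by $e^{ph(z)}$.

Let $\cA$ consist of all subsets of the standard basis of linear forms. In the situation of Theorem \ref{t:main}, we add all sets of at most $n+1$ of the forms $a_j$ defining the $H_j$. This collection is countable.

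Call a sequence $r_k\to\infty$ \emph{tame} if $T(tr_k)=O(T(r_k))$ for each $t>0$. Write $T_k=T(r_k)$.

\begin{lem}\label{l:limit}
Every tame sequence has a subsequence with the following property. There are entire functions $h_k$ with $h_k(0)=0$ such that, for $F_k(z)=e^{-h_k(z)}F(r_kz)$ and all $A\in\cA$,
\[
T_k^{-1}\log\|F_k\|\to u,\qquad T_k^{-1}\log|W_A(F_k)|\to w_A\qquad\text{in }\Lloc(\bC^m),
\]
with $u$ and $w_A$ plurisubharmonic. Writing $w$ for $w_A$ when $|A|=n+1$, we have for $t>0$
\begin{equation}\label{eq:means}
\M_tu=\lim T(tr_k)/T_k,\qquad \M_tw=\lim N_W(tr_k)/T_k\ge0 .
\end{equation}
\end{lem}

\begin{proof}
Put $v_k=T_k^{-1}\log\|F(r_k\,\cdot)\|$. By tameness, the measures $\Delta v_k$ have locally bounded mass, and hence so do the positive currents $dd^cv_k$. Let $\chi$ be a radial mollifier. Then $v_k*\chi-v_k$ is bounded in $\Lloc$, and a subsequence of $dd^c(v_k*\chi)$ converges in $C^\infty$. The operator $dd^c$ maps the Fr\'echet space of real smooth functions on $\bC^m$ onto that of closed real $(1,1)$-forms. By the open mapping theorem, $dd^c(v_k*\chi)=dd^c\psi_k$ for a convergent sequence $\psi_k$.

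Thus $v_k-T_k^{-1}\re h_k-c_k$ is bounded in $\Lloc$, for some entire $h_k$ with $h_k(0)=0$ and some constants $c_k$. Averaging over $1\le|z|\le2$ shows that the $c_k$ are bounded. Now (S1) gives $u$.

The functions $T_k^{-1}\log|W_A(F_k)|$ are locally bounded above by Cauchy's estimates. Also
\[
\M_t\log|W_A(F_k)|=\M_{tr_k}\log|W_A(F)|+O(\log r_k).
\]
Since means increase with the radius and $\log r_k=o(T_k)$, this is at least $-o(T_k)$. We obtain the $w_A$ from (S1) and a diagonal argument, and \eqref{eq:means} from (S2).
\end{proof}

We call the collection $(u,w_A)$ a \emph{scaling limit}. Note that $\M_1u=1$. Put $\sigma_0=w_\emptyset=0$, and let $\sigma_p$ be the maximum of the $w_A$ over the $p$-element subsets $A$ of a basis belonging to $\cA$. As $W_A$ is multilinear and alternating in $A$, the choice of basis does not matter. We have $\sigma_1=u$ and $\sigma_{n+1}=w$. The \emph{exponents} of the limit are
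\[
s_p=\sigma_p-\sigma_{p-1},\qquad 1\le p\le n+1 .
\]

\subsection{Restriction to curves}\label{ss:curves}

\begin{lem}\label{l:curves}
After passing to a subsequence, the following holds for almost every $\gamma\in\cC$ and almost every basis $E$ of linear forms. The function $t\mapsto T_k^{-1}\log|W_A(F_k;\gamma_t)|$ converges in $\Lloc(\bC)$ to $w_A\circ\gamma$ if $A\in\cA$, and to $\sigma_{|A|}\circ\gamma$ if $A\subset E$.
\end{lem}

\begin{proof}
As $P$ runs over the non-zero polynomials of bounded degree in a fixed set of variables, the functions $\log(|P|/\|P\|)$ are bounded in $\Lloc$, by (S1). Apply this, for each $z$, to $W_A(F_k;\gamma)$ as a polynomial in $b$. It follows that
\begin{equation}\label{eq:jets}
T_k^{-1}\log|W_A(F_k;\gamma)|\to w_A(\gamma(0))\quad\text{in }\Lloc(\cC),\qquad A\in\cA .
\end{equation}
If we regard $W_A(F_k;\gamma)$ as a polynomial in $(A,b)$, we get in the same way convergence to $\sigma_{|A|}(\gamma(0))$, jointly in $(A,\gamma)$. The flow preserves measure, so the lemma follows from Fubini's theorem.
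\end{proof}

\begin{lem}\label{l:concave}
We have $s_1\ge\dots\ge s_{n+1}$. Moreover, $w_{A\cup\{a\}}\le w_A+w_{\{a\}}$ whenever $a\notin A$ and $A\cup\{a\}\in\cA$.
\end{lem}

\begin{proof}
Along any curve, Jacobi's identity reads $\Wr(W_{A,a},W_{A,a'})=W_A\,W_{A,a,a'}$. Together with Lemma \ref{l:curves}, \eqref{eq:derivative} and (S3), it gives
\[
w_{A\cup\{a,a'\}}-w_{A\cup\{a'\}}\le w_{A\cup\{a\}}-w_A .
\]
Iterating, we get the second claim. The same argument for subsets of $E$ gives $\sigma_{p+1}-\sigma_p\le\sigma_p-\sigma_{p-1}$.
\end{proof}

\subsection{Unramified limits}\label{ss:unramified}
Call a scaling limit \emph{unramified} if $\M_tw=0$ for all $t>0$. In the situation of Theorem \ref{t:main}, write $u_j=w_{\{a_j\}}$.

\begin{lem}\label{l:unramified}
Under the hypotheses of Theorem \ref{t:main} or Theorem \ref{t:ram}, the map $f$ is transcendental and all its scaling limits are unramified. In the first case, moreover,
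\begin{equation}\label{eq:equality}
\sum_{j\in J}(u-u_j)=(n+1)u-w\quad\text{almost everywhere}.
\end{equation}
\end{lem}

\begin{proof}
For Theorem \ref{t:ram}, this is \eqref{eq:means}. Assume the hypotheses of Theorem \ref{t:main}. If $F$ were polynomial, the forms $a_j$ would lie in the proper subspace $\{a\mid\deg a(F)<\deg F\}$. There would then be at most $n$ of them, which is impossible. So $f$ is transcendental.

For each $I\subset J$ with $|I|=n+1$, we have $u=\max_{j\in I}u_j$, and $w\le\sum_{j\in I}u_j$ by Lemma \ref{l:concave}. In particular, at any point at most $n$ of the $u_j$ are smaller than $u$. Choosing $I$ to contain their indices, we see that the left side of \eqref{eq:equality} is at most the right side. On the other hand,
\[
\M_t(u-u_j)=\lim m_f(tr_k,H_j)/T_k\ge\delta(H_j)\,\M_tu .
\]
Summing over $j$ and using $\M_tw\ge0$, we obtain both $\M_tw=0$ and \eqref{eq:equality}.
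\end{proof}

In an unramified limit, $w$ is plurisubharmonic with vanishing means. It is therefore pluriharmonic, and $w=\re\psi$ for an entire $\psi$ with $\psi(0)=0$. Adding $T_k\psi/(n+1)$ to $h_k$, \emph{we always normalise unramified limits so that $w=0$}. By Lemma \ref{l:concave}, we then have
\begin{equation}\label{eq:positive}
\sum_ps_p=0,\qquad\sigma_p\ge0,\qquad\sigma_n\ge u/n,\qquad|s_p|\le nu .
\end{equation}

\subsection{Holomorphic symmetric differentials}\label{ss:differentials}
For $\xi\in\bC^m$, write $\partial s(z)\xi=\sum_l\xi_l\,\partial s/\partial z_l$. Define
\[
P_d(z,\xi)=e_d\big(2\partial s_1(z)\xi,\dots,2\partial s_{n+1}(z)\xi\big).
\]
This is a form of degree $d$ in $\xi$ whose coefficients are, a priori, measurable functions of $z$.

\begin{prop}\label{p:holomorphic}
In an unramified limit, the exponents are locally Lipschitz, and
\begin{equation}\label{eq:gradient}
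|\nabla s_p(z)|\le C\,r^{-1}\M_{4r}u\qquad\text{for almost all }|z|<r,
\end{equation}
with $C$ depending only on $m$ and $n$. The coefficients of $P_d$ agree almost everywhere with entire functions.
\end{prop}

\begin{proof}
The evaluation map $(\gamma,t)\mapsto\gamma(t)$ is a submersion and $s_p\in W^{1,1}_{\mathrm{loc}}$. Hence $\partial(s_p\circ\gamma)=\partial s_p(\gamma)\gamma'$ for almost every $\gamma$. By Lemma \ref{l:curves}, \eqref{eq:positive} and (S2), for almost every $(\gamma,E)$ we may apply Proposition \ref{p:ode}, on any disc, to the functions $a(F_k\circ\gamma)$, $a\in E$. For $B$ we can take any positive upper bound of $u\circ\gamma$ on that disc.

Let $U\subset\cC$ be the open set where $|z|<r$ and all $|b_i|<r/n$. Curves in $U$ map $\Delta_1$ into the ball of radius $2r$. On this ball $u\le C\M_{4r}u$, because $u\ge0$ is subharmonic. Put $G(\gamma)=|\partial s_p(z)b_1|$. Proposition \ref{p:ode}(b) says that $G(\gamma_t)\le C\M_{4r}u$ for almost all $(\gamma,t)\in U\times\Delta_{1/8}$. Letting $t\to0$ outside a null set, we get the same bound for $G$ almost everywhere on $U$. This is \eqref{eq:gradient}. A plurisubharmonic function is the limit of its local averages, so the $\sigma_p$ are themselves locally Lipschitz.

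The function $\Phi(\gamma)=P_d(z,b_1)$ is thus locally bounded on $\cC$. By Proposition \ref{p:ode}(a), for almost every $\gamma$ the function $t\mapsto\Phi(\gamma_t)$ is holomorphic after a change on a null set. So for any test function $\eta$ on $\cC$, the smooth function
\[
t\mapsto\int\Phi(\gamma_t)\eta(\gamma)\,d\gamma=\int\Phi(\gamma)\eta(\gamma_{-t})\,d\gamma
\]
is holomorphic. Applying $\partial/\partial\bar t$ at $t=0$, we find that $\overline{D}\Phi=0$ as a distribution, where $D=b_1\cdot\partial_z+2b_2\cdot\partial_{b_1}+\cdots$ generates the flow. As $\Phi$ is holomorphic in $b$, this means that
\[
\sum_l\bar\xi_l\,\frac{\partial P_d}{\partial\bar z_l}(z,\xi)=0 .
\]
The monomials $\bar\xi_l\xi^\alpha$ are linearly independent. Therefore every coefficient of $P_d$ is annihilated by every $\partial/\partial\bar z_l$.
\end{proof}

\section{The order of growth}\label{s:order}

In this section, we assume the hypotheses of Theorem \ref{t:main} or Theorem \ref{t:ram}. We use them only through Lemma \ref{l:unramified} and the finiteness of the lower order.

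\subsection{Recollections on P\'olya peaks}
Following Drasin and Shea \cite{DS}, put
\[
\rho^*=\sup\Big\{\kappa\ \Big|\ \limsup_{r,t\to\infty}\frac{T(tr)}{t^\kappa T(r)}=\infty\Big\},\qquad
\rho_*=\inf\Big\{\kappa\ \Big|\ \liminf_{r,t\to\infty}\frac{T(tr)}{t^\kappa T(r)}=0\Big\}.
\]
The order and lower order lie in the interval $[\rho_*,\rho^*]\subset[0,\infty]$. They prove that for every finite $\kappa>0$ in this interval there are $r_k\to\infty$ and $\epsilon_k\to0$ with
\begin{equation}\label{eq:peaks}
T(tr_k)\le(1+\epsilon_k)\,t^\kappa\,T(r_k)\qquad\text{for }\epsilon_k\le t\le1/\epsilon_k .
\end{equation}
If $\rho_*=\rho^*=\kappa<\infty$, then the definitions and the monotonicity of $T$ show that for each $\epsilon>0$,
\begin{equation}\label{eq:potter}
T(tr)\le C_\epsilon\max(t^{\kappa+\epsilon},t^{\kappa-\epsilon})\,T(r)\qquad\text{whenever $r$ and $tr$ are large}.
\end{equation}

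\subsection{Rationality of the order}

\begin{lem}\label{l:zero}
We have $\rho^*>0$.
\end{lem}

\begin{proof}
Suppose $\rho^*=0$. By \eqref{eq:potter}, every sequence is tame, and a scaling limit satisfies $\M_ru=o(r)$. By \eqref{eq:gradient}, the exponents are constant. So $u=1$, and $\sigma_n$ is a positive constant by \eqref{eq:positive}.

For $\gamma\in\cC$, consider the linear form
\[
\Lambda_k(\gamma)=\det\big((F_k\circ\gamma)(0),\dots,(F_k\circ\gamma)^{(n-1)}(0),\ \cdot\ \big).
\]
It depends only on the $(n-1)$-jet of $\gamma$ at $0$. By \eqref{eq:jets}, $T_k^{-1}\log\|\Lambda_k\|\to\sigma_n$ in $\Lloc(\cC)$. Up to a constant factor, the kernel $K(x,t)$ along $\gamma$ is $\Lambda_k(\gamma_x)(F_k(\gamma(t)))$. We can apply Proposition \ref{p:ode}(c) with $B=1$ and $R$ arbitrarily large. Hence $T_k^{-1}\log^+|K|\to0$ locally in measure in $(\gamma,x,t)$.

For $x\ne t$, the $(n-1)$-jet at $x$ and the value at $t$ are linear coordinates on $\cC$. By Fubini's theorem, we can therefore pass to a subsequence and fix one $\gamma$ such that, with $\Lambda_k=\Lambda_k(\gamma)$,
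\[
T_k^{-1}\log\|\Lambda_k\|\to\sigma_n,\qquad T_k^{-1}\log^+|\Lambda_k(F_k)|\to0\ \text{ locally in measure on }\bC^m .
\]
The latter functions are plurisubharmonic and locally bounded, so their spherical means tend to zero. However,
\[
\M_1\log|\Lambda_k(F_k)|=\M_{r_k}\log|\Lambda_k(F)|\ge\M_1\log|\Lambda_k(F)|\ge\log\|\Lambda_k\|-O(1).
\]
The last step holds because $\M_1\log|a(F)|$ is finite and continuous on the sphere $\|a\|=1$. Thus $\sigma_n\le0$, a contradiction.
\end{proof}

\begin{lem}\label{l:degree}
Let $\kappa>0$. Suppose a scaling limit satisfies $\M_ru\le C_\epsilon\max(r^{\kappa+\epsilon},r^{\kappa-\epsilon})$ for all $r,\epsilon>0$. Then $s_p(0)=0$ for all $p$, the non-zero coefficients of $P_d$ are homogeneous polynomials of degree $d(\kappa-1)$, and $\kappa\in\cO_n$.
\end{lem}

\begin{proof}
Letting $r\to0$ gives $u(0)=0$, so $s_p(0)=0$ by \eqref{eq:positive}. By Proposition \ref{p:holomorphic}, a coefficient of $P_d$ is an entire function, bounded on $|z|<r$ by a constant times $\max(r^{\kappa-1+\epsilon},r^{\kappa-1-\epsilon})^d$. Cauchy's estimates, with $r\to\infty$ and with $r\to0$, kill all its homogeneous terms of degree different from $d(\kappa-1)$.

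If all the $P_d$ vanished, the exponents would be constant, hence zero, contradicting $\M_1u=1$. Also $P_1=0$. So $d(\kappa-1)$ is a non-negative integer for some $d$ with $2\le d\le n+1$.
\end{proof}

\begin{cor}\label{c:order}
We have $\rho_*=\rho^*=\rho\in\cO_n$. Every sequence $r_k\to\infty$ is tame, and every scaling limit satisfies the conclusions of Lemma \ref{l:degree} with $\kappa=\rho$.
\end{cor}

\begin{proof}
The interval $[\rho_*,\rho^*]\cap(0,\infty)$ is non-empty, by Lemma \ref{l:zero} and because $\rho_*\le\rho<\infty$. By \eqref{eq:peaks} and Lemma \ref{l:degree}, it is contained in the discrete set $\cO_n$. So $\rho_*=\rho^*$, and the rest follows from \eqref{eq:potter}.
\end{proof}

\subsection{Homogeneity}
Fix a scaling limit and put
\[
Q(z,X)=X^{n+1}+\sum_{d=2}^{n+1}(-\rho)^{-d}P_d(z,z)\,X^{n+1-d}.
\]
By Corollary \ref{c:order}, $P_d(z,z)$ is zero or homogeneous of degree $d\rho$. Let $\varphi_1(z),\dots,\varphi_{n+1}(z)$ be the roots of $Q(z,\cdot)$. Their sum is zero. As multisets,
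\begin{equation}\label{eq:roots}
\{\varphi_i(e^\tau z)\}=\{e^{\rho\tau}\varphi_i(z)\}\quad(\tau\in\bC),\qquad\qquad
\{2\partial s_p(z)z\}=\{\rho\,\varphi_i(z)\}\quad\text{almost everywhere}.
\end{equation}

\begin{prop}\label{p:homogeneous}
For every $z$, the exponents $s_p(z)$ are the numbers $\re\varphi_i(z)$, arranged in decreasing order.
\end{prop}

\begin{proof}
Write $s=(s_1,\dots,s_{n+1})$, and let $\tilde s$ be the vector of the $\re\varphi_i$ in decreasing order. Both are continuous. By \eqref{eq:roots}, for almost all $z$ and $r$, the vector $\frac{d}{dr}s(rz)$ is $\rho r^{\rho-1}$ times a permutation of $\tilde s(z)$. Integrate over $0\le r\le1$ and use $s(0)=0$. We see that $s(z)$ is a convex combination of permutations of $\tilde s(z)$; by continuity, this holds for all $z$. Hence $|s|\le|\tilde s|$ in the Euclidean norm. As both vectors are ordered, equality holds only if $s=\tilde s$.

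Now restrict to a line $t\mapsto t\zeta$ on which \eqref{eq:roots} holds almost everywhere; almost every line is of this kind. Put $c=\sum_i|\varphi_i(\zeta)|^2$. On this line, $|\nabla s|^2=c\rho^2|t|^{2\rho-2}$. The $\sigma_p$ are subharmonic and locally Lipschitz, so
\[
\Delta|s|^2=2|\nabla s|^2+2\sum_{p=1}^n(s_p-s_{p+1})\,\Delta\sigma_p\ \ge\ 2c\rho^2|t|^{2\rho-2}=\Delta\big(\tfrac c2|t|^{2\rho}\big).
\]
Thus the mean of $|s|^2$ over the circle $|t|=r$ is at least $\frac c2r^{2\rho}$. On the other hand,
\[
|\tilde s|^2=\tfrac12\sum_i|\varphi_i|^2+\tfrac12\re\sum_i\varphi_i^2,
\]
and $\sum_i\varphi_i^2$ is a polynomial vanishing at the origin. So the mean of $|\tilde s|^2$ is exactly $\frac c2r^{2\rho}$. Therefore $s=\tilde s$ on almost every line, and hence everywhere.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:ram} and \ref{t:structure}]
Theorem \ref{t:structure} follows from Corollary \ref{c:order} and Proposition \ref{p:homogeneous}, since $u=s_1\ne0$. By \eqref{eq:roots}, $u$ is positively homogeneous of degree $\rho$, so $\M_tu=t^\rho$. In view of \eqref{eq:means}, every sequence $r_k\to\infty$ has a subsequence along which $T(tr_k)/T(r_k)\to t^\rho$. This proves Theorem \ref{t:ram}, and also parts (i) and (ii) of Theorem \ref{t:main}.
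\end{proof}

\section{Deficient hyperplanes}\label{s:count}

It remains to prove parts (iii) and (iv) of Theorem \ref{t:main}. We assume its hypotheses and fix a scaling limit.

\subsection{The spectral cover}
Let $\Omega\subset\bC^m$ be the Zariski open set on which $Q(z,\cdot)$ has the largest number of distinct non-zero roots. It is connected and $\bC^\times$-invariant. Put
\[
\Sigma=\{(z,X)\mid z\in\Omega,\ Q(z,X)=0\},\qquad\Sigma^\circ=\{\re X<u(z)\}\subset\Sigma,\qquad\Sigma^-=\{\re X<0\}\subset\Sigma^\circ .
\]
The projection $\Sigma\to\Omega$ is a finite covering; we call its local sections \emph{branches}. The multiplicity $\mu$ of the root $X$ is locally constant on $\Sigma$. A branch vanishes either identically or nowhere. Let $e$ be the number of non-zero roots over a point of $\Omega$, counted with multiplicity.

\begin{lem}\label{l:sectors}
The map $\Sigma^-\to\Omega/\bC^\times$ is a locally trivial fibration. Each fibre is a disjoint union of sectors of angle $\pi/\rho$; counted with multiplicity $\mu$, there are $e\rho$ of them. In particular, every component of $\Sigma^-$ meets every fibre.
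\end{lem}

\begin{proof}
Over a small ball in $\Omega/\bC^\times$, choose a holomorphic section $\zeta(x)$ and a holomorphic function $\lambda(x)$ such that $e^{\rho\lambda(x)}$ is a given non-zero root at $\zeta(x)$. By \eqref{eq:roots}, the corresponding component of $\Sigma$ over the ball is parametrised bijectively by
\[
(x,\tau)\mapsto\big(e^{\tau-\lambda(x)}\zeta(x),\ e^{\rho\tau}\big),\qquad\tau\in\bC/2\pi iq\bZ,
\]
where $q$ is the denominator of $\rho$. This component has degree $q$ over its image in $\Omega$. The condition $\re e^{\rho\tau}<0$ does not involve $x$, and it defines $q\rho$ strips of width $\pi/\rho$. The last assertion holds because $\Omega/\bC^\times$ is connected.
\end{proof}

\subsection{Hyperplanes and sheets}

\begin{lem}\label{l:match}
At almost every point, the $n+1$ smallest of the numbers $u_j$ are $s_{n+1},\dots,s_1$, and all the others equal $u$.
\end{lem}

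\begin{proof}
Take a point where \eqref{eq:equality} holds and all $w_A$ are finite. Choose $I\subset J$ with $|I|=n+1$ containing every $j$ with $u_j<u$. Let $v_1\le\dots\le v_{n+1}$ be the values $u_j$, $j\in I$. Then $\sum_iv_i=0$ by \eqref{eq:equality}.

Given $i$, we have $\sigma_{n+2-i}=w_A$ for some set $A$ of $n+2-i$ of the forms $a_j$, $j\in I$. This set contains one of the $i$ forms corresponding to $v_1,\dots,v_i$. Lemma \ref{l:concave} gives $\sigma_{n+2-i}\le\sigma_{n+1-i}+v_i$, that is, $s_{n+2-i}\le v_i$. Both sides sum to zero over $i$, so equality holds for each $i$.
\end{proof}

Let $\Sigma_j$ be the set of $(z,X)\in\Sigma^\circ$ such that $u_j=\re\varphi$ near $z$, where $\varphi$ is the branch through $(z,X)$.

\begin{lem}\label{l:sheets}
Each $\Sigma_j$ is a non-empty union of components of $\Sigma^\circ$, and $u_j=u$ almost everywhere outside the projection of $\Sigma_j$. A point of $\Sigma^\circ$ of multiplicity $\mu$ lies in exactly $\mu$ of the sets $\Sigma_j$.
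\end{lem}

\begin{proof}
Let $z_0\in\Omega$. Choose $\alpha<\beta<u(z_0)$ so that every root at $z_0$ has real part either less than $\alpha$ or equal to $u(z_0)$. On a small ball around $z_0$, each branch satisfies $\re\varphi<\alpha$ throughout, or $\re\varphi>\beta$ throughout. In the first case we call it \emph{low}.

By Lemma \ref{l:match} and Proposition \ref{p:homogeneous}, $u_j$ avoids $[\alpha,\beta]$ almost everywhere on the ball. Its truncation to $[\alpha,\beta]$ is thus a $W^{1,1}$ function with at most two values, and so is constant. Hence either $u_j\ge\beta$ on the ball, or $u_j\le\alpha$ on the ball. In the second case we call $u_j$ \emph{low}.

Almost everywhere, the low $u_j$ and the real parts of the low branches form the same multiset. The sum of the low $u_j$ is therefore pluriharmonic. Each of them is plurisubharmonic, so each is pluriharmonic. By real analyticity, the two multisets of \emph{functions} coincide. Finally, distinct branches have distinct real parts as functions, since by homogeneity they cannot differ by a non-zero constant.

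It follows that $\Sigma_j$ is open and closed in $\Sigma^\circ$, and that the multiplicities are as stated. At almost every $z_0$ with $u_j(z_0)<u(z_0)$, Lemma \ref{l:match} shows that $u_j$ is low, so $z_0$ is in the projection of $\Sigma_j$. Such points form a set of positive measure, because $\M_1(u-u_j)\ge\delta(H_j)>0$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{t:main}(iii)]
By Lemma \ref{l:sheets}, $|J|$ is at most the number of components of $\Sigma^\circ$, counted with multiplicity $\mu$. Let $Z$ be the set of $z\in\Omega$ at which all the roots lie on one real line in $\bC$. This line passes through $0$, as the roots sum to zero. The set $Z$ is real analytic and $\bC^\times$-invariant.

Suppose first that $Z=\Omega$. Then the ratios of non-zero branches are real, hence locally constant. Let $\Omega^+=\{z\in\Omega\mid u(z)>0\}$. This is the set where the non-zero branches have non-zero real part, and it is the projection of $\Sigma^-$. On a punctured line in $\Omega$, its complement consists of rays spaced $\pi/\rho$ apart. So $2\rho\in\bZ$, and $\Omega^+$ has at most $2\rho$ components by Lemma \ref{l:sectors}. Over $\Omega^+$, distinct roots have distinct real parts. Thus $\Sigma^\circ\to\Omega^+$ is a covering, of total multiplicity at most $n$ over each point. This gives $|J|\le2n\rho$.

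Now suppose that $Z\ne\Omega$, so that $Z$ is nowhere dense. Consider a component of $\Sigma^\circ$ on which $X\ne0$. It contains a point $(z,X)$ with $z\notin Z$. The convex hull of the roots at $z$ is then a polygon with non-empty interior. The path $\theta\mapsto(e^{i\theta}z,e^{i\rho\theta}X)$ in $\Sigma$ leaves $\Sigma^\circ$ exactly when the functional $\re(e^{i\rho\theta}\,\cdot)$ attains its maximum over the polygon at $X$. The values of $e^{i\rho\theta}$ for which this happens form an arc, a point, or the empty set. The complement in the circle is therefore connected, and it contains all values with $\re(e^{i\rho\theta}X)<0$. So we can move along the path, inside $\Sigma^\circ$, to a point of $\Sigma^-$. Our component thus contains a component of $\Sigma^-$. By Lemma \ref{l:sectors}, components of this kind have total multiplicity at most $e\rho$.

The zero branch, if present, has multiplicity $n+1-e$, and its part of $\Sigma^\circ$ is a copy of $\Omega^+$. The complement of $\Omega^+$ in $\Omega$ is the real analytic set where all $\re\varphi_i$ vanish. It lies in $Z$ and meets each line through the origin in finitely many rays. It therefore has real codimension at least two, and $\Omega^+$ is connected. Since $\rho\ge1$, we conclude that
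\[
|J|\le e\rho+(n+1-e)\le(n+1)\rho\le2n\rho .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(iv) and Corollary \ref{c:line}]
Let $n=1$. Then $Q=X^2-P(z)$ with $P$ homogeneous of degree $2\rho$, and $u=|\re\sqrt P|$. The set $\Sigma^\circ=\Sigma^-$ projects homeomorphically onto $\Omega^+$. By Lemma \ref{l:sheets}, $u-u_j$ equals $2u$ on the projection of $\Sigma_j$ and vanishes almost everywhere else.

By Lemma \ref{l:sectors}, $\Sigma_j$ contains the same number $p_j$ of the $2\rho$ sectors over each line in $\Omega$. On a given line, $u$ has the same integral over the unit arc of each sector. Averaging over lines, we get
\[
\lim_k m_f(r_k,H_j)/T_k=\M_1(u-u_j)=2\cdot\frac{p_j}{2\rho}\,\M_1u=\frac{p_j}{\rho}.
\]
Every sequence is tame, so we may choose $r_k$ such that the left side is $\delta(H_j)$. This proves (iv).

Finally, $\Omega^+=P^{-1}(\bC\setminus(-\infty,0])$ is the product of a slit plane and the Milnor fibre $\{P=1\}$. The number of components of this fibre is the greatest common divisor $g$ of the multiplicities of the irreducible factors of $P$; see \cite[Chapter 3]{Di}. Thus $|J|\le g$, and $g$ divides $2\rho$. If $|J|>\rho$, then $g=2\rho$, and $P$ is a power of a linear form.
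\end{proof}

\appendix
\section{Extremal maps}\label{s:examples}

We show here that the list of orders and the bound $2n\rho$ in Theorem \ref{t:main} cannot be improved. It is enough to take $m=1$. Indeed, if we regard a curve as a map on $\bC^m$ depending only on $z_1$, then $T$ and $m_f$ are replaced, up to bounded terms, by averages over the radius $|z_1|$. The order is unchanged and the deficiencies do not decrease. By \eqref{eq:defect}, we need only lower bounds for the deficiencies.

\subsection{All orders occur}
Let $2\le q\le n+1$ and $k\ge0$. Put $\nu=k+q$, $\rho=\nu/q$, $d=n+1-q$ and $\varepsilon=e^{2\pi i/\nu}$. The Meijer function
\[
y(t)=\frac1{2\pi i}\int_{1-i\infty}^{1+i\infty}\prod_{l=0}^{q-1}\Gamma\Big(x+\frac l\nu\Big)\Big(\frac{t^\nu}{\nu^q}\Big)^{-x}dx
\]
extends from the positive axis to an entire solution of $y^{(q)}=(-1)^qt^ky$. Its derivatives of order less than $q$ at $0$ are non-zero, as one sees from the residues. For $|\arg t|\le\pi/\rho$, it is asymptotic to $\exp(-t^\rho/\rho)$ times a non-zero multiple of a power of $t$; see \cite[\S5.7]{Lu}.

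Let $Y$ be the $d$-fold primitive of $y$ which decays along the positive axis. Its derivatives of order less than $d$ at $0$ are non-zero multiples of moments of $y$, and these are non-zero by Mellin inversion. So $Y^{(l)}(0)\ne0$ for $0\le l\le n$. Integrating the asymptotics gives
\begin{equation}\label{eq:indicator}
r^{-\rho}\log|Y(re^{i\theta})|\to-\rho^{-1}\cos\rho\theta\qquad\text{for }|\theta|\le\pi/\rho,\ \ |\theta|\ne\pi/2\rho,
\end{equation}
and the corresponding upper bound is uniform in $|\theta|\le\pi/\rho$.

Let $F$ be a basis of the solution space $V$ of the equation $g^{(n+1)}=(-1)^qt^kg^{(d)}$. Non-zero elements of $V$ define hyperplanes. The space $V$ contains the polynomials of degree less than $d$ and the functions $Y_j(t)=Y(\varepsilon^jt)$, $j\in\bZ/\nu\bZ$. By Vandermonde's determinant, any $n+1$ or fewer of the $Y_j$ are linearly independent, and any $q$ of them are independent modulo these polynomials. So the $Y_j$, together with $d$ generic polynomials of degree less than $d$, are in general position.

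For all but finitely many directions $\theta$, formula \eqref{eq:indicator} applies to exactly $q$ of the $Y_j$. The resulting limits are $-\rho^{-1}\cos(\rho\theta+2\pi l/q)$, $0\le l<q$, and their sum is zero. Let $h(\theta)$ be their maximum. These $q$ functions and the polynomials span $V$, so $r^{-\rho}\log\|F(re^{i\theta})\|\to h(\theta)$. If $\bar h>0$ denotes the mean of $h$, then the uniform upper bound and Fatou's lemma give
\[
\limsup_{r\to\infty}r^{-\rho}T(r)\le\bar h,\qquad\sum_j\liminf_{r\to\infty}r^{-\rho}m_f(r,Y_j)\ge q\bar h .
\]
Thus the order is $\rho$ and $\sum_j\delta(Y_j)\ge q$. Each of the $d$ polynomials has deficiency one, so the total is $n+1$. When $q=n+1$, there are exactly $(n+1)\rho$ hyperplanes.

\subsection{The bound $2n\rho$ is attained}
Let $2\rho\ge2$ be an integer. For $n=1$ and $q=2$, the construction above gives a meromorphic function of order $\rho$ with $2\rho$ values $c_j$ of deficiency $1/\rho$. We may assume that they are finite. Compose this function with the Veronese embedding $\bP^1\to\bP^n$. Hyperplanes then correspond to polynomials in $x$ of degree at most $n$.

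For each $j$ and each $1\le l\le n$, choose a generic such polynomial divisible by $(x-c_j)^l$. Its deficiency is at least $l/(n\rho)$. These $2n\rho$ lower bounds add up to $n+1$.

It remains to check general position. The subspaces from which the polynomials are chosen are osculating subspaces of a rational normal curve. Osculating subspaces of dimensions $d_j$ at distinct points span a space of dimension $\min(n+1,\sum d_j)$. Hence any $p\le n+1$ of our subspaces span at least $p$ dimensions. By Rado's theorem on independent transversals, generic elements of them are in general position.

\begin{thebibliography}{MTV13}

\bibitem[Br]{Br} D. Brotbek, \emph{On the hyperbolicity of general hypersurfaces}, Publ. Math. IH\'ES 126 (2017), 1--34.

\bibitem[Ca]{Ca} H. Cartan, \emph{Sur les z\'eros des combinaisons lin\'eaires de $p$ fonctions holomorphes donn\'ees}, Mathematica (Cluj) 7 (1933), 5--31.

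\bibitem[Di]{Di} A. Dimca, \emph{Singularities and topology of hypersurfaces}, Springer, 1992.

\bibitem[Dr]{Dr} D. Drasin, \emph{Proof of a conjecture of F. Nevanlinna concerning functions which have deficiency sum two}, Acta Math. 158 (1987), 1--94.

\bibitem[DS]{DS} D. Drasin and D. Shea, \emph{P\'olya peaks and the oscillation of positive functions}, Proc. Amer. Math. Soc. 34 (1972), 403--411.

\bibitem[E1]{E1} A. Eremenko, \emph{Meromorphic functions with small ramification}, Indiana Univ. Math. J. 42 (1993), 1193--1218.

\bibitem[E2]{E2} A. Eremenko, \emph{Extremal holomorphic curves for defect relations}, J. Anal. Math. 74 (1998), 307--323.

\bibitem[E3]{E3} A. Eremenko, \emph{Holomorphic curves with few inflection points}, note in the author's collection of unsolved problems.

\bibitem[ES]{ES} A. Eremenko and M. Sodin, \emph{The value distribution of meromorphic functions and meromorphic curves from the point of view of potential theory}, St. Petersburg Math. J. 3 (1992), 109--136.

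\bibitem[GS]{GS} M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992), 165--246.

\bibitem[Ho]{Ho} L. H\"ormander, \emph{Notions of convexity}, Birkh\"auser, 1994.

\bibitem[KP]{KP} S. Karp and K. Purbhoo, \emph{Universal Pl\"ucker coordinates for the Wronski problem and positivity in real Schubert calculus}, arXiv:2309.04645.

\bibitem[Lu]{Lu} Y. Luke, \emph{The special functions and their approximations}, Vol. I, Academic Press, 1969.

\bibitem[MTV09]{MTV1} E. Mukhin, V. Tarasov and A. Varchenko, \emph{Schubert calculus and representations of the general linear group}, J. Amer. Math. Soc. 22 (2009), 909--940.

\bibitem[MTV13]{MTV2} E. Mukhin, V. Tarasov and A. Varchenko, \emph{Bethe subalgebras of the group algebra of the symmetric group}, Transform. Groups 18 (2013), 767--801.

\bibitem[Ne]{Ne} F. Nevanlinna, \emph{\"Uber eine Klasse meromorpher Funktionen}, Seventh Congress of Scandinavian Mathematicians (Oslo, 1929), 81--83.

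\bibitem[No]{No} J. Noguchi, \emph{A relation between order and defects of meromorphic mappings of $\bC^n$ into $\bP^N(\bC)$}, Nagoya Math. J. 59 (1975), 97--106.

\bibitem[Pf]{Pf} A. Pfluger, \emph{Zur Defektrelation ganzer Funktionen endlicher Ordnung}, Comment. Math. Helv. 19 (1946), 91--104.

\bibitem[Pu]{Pu} K. Purbhoo, \emph{An identity in the Bethe subalgebra of $\bC[\mathfrak S_n]$}, Proc. London Math. Soc. 127 (2023).

\bibitem[St]{St} W. Stoll, \emph{Die beiden Haupts\"atze der Wertverteilungstheorie bei Funktionen mehrerer komplexer Ver\"anderlichen I, II}, Acta Math. 90 (1953) and 92 (1954).

\bibitem[Vi]{Vi} A. Vitter, \emph{The lemma of the logarithmic derivative in several complex variables}, Duke Math. J. 44 (1977), 89--104.

\bibitem[We]{We} A. Weitsman, \emph{Meromorphic functions with maximal deficiency sum and a conjecture of F. Nevanlinna}, Acta Math. 123 (1969), 115--139.

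\end{thebibliography}
\end{document}
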